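\documentclass[a4paper,11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\DD{\mathbb{D}}
\newcommand\EE{\mathbb{E}}
\newcommand\Ent{\mathsf{H}}
\newcommand\dual{\triangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\begin{document}
\title{On lower bounds for the face numbers of\\ general centrally symmetric polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Stanley proved in 1987 that the crosspolytope minimizes all face numbers among
simplicial centrally symmetric $d$-polytopes. We show that, for each $k$ and
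all large $d$, it is the unique minimizer of the number of $k$-faces among
\emph{all} centrally symmetric $d$-polytopes. The bound remains correct in
exponential order for $k=o(d)$. Both results come from a sharp inequality for
flag numbers, valid in every dimension, which contains Kalai's flag conjecture
and a weighted form of his $3^d$-conjecture.
\end{abstract}

\section{Introduction}

Let $P=-P$ be a convex $d$-polytope that is symmetric about the origin, a
\emph{cs polytope}, and let $f_k(P)$ be the number of its $k$-faces. Like any
$d$-polytope it satisfies $f_k(P)\ge\binom{d+1}{k+1}$. We ask how much more is
forced by the symmetry.

For simplicial polytopes the answer is known. After work of B\'ar\'any and
Lov\'asz \cite{BL}, Stanley \cite{Sta} established that
\begin{equation}\label{eq:stanley}
 f_k(P)\ \ge\ 2^{k+1}\tbinom{d}{k+1}+\tbinom dk\,(f_0(P)-2d)
 \qquad\text{for }0\le k\le d-2 .
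\end{equation}
The first term is the number of $k$-faces of the crosspolytope $C_d^\dual$, the
polar of the cube $C_d$. For general cs polytopes there are the inequality
$\log f_0\cdot\log f_{d-1}\ge cd$ of Figiel, Lindenstrauss and Milman
\cite{FLM}, the bounds of A'Campo-Neuen \cite{AC} on the toric $h$-vector, and
an elementary estimate for the number of edges by Ammann and L\"oh \cite{AL};
see also the survey \cite{Nov}. The subject has been guided by the conjectures
of Kalai \cite{Kal}, of which we recall two.

{\bf Conjecture A.} A cs $d$-polytope satisfies $1+f_0+\dots+f_{d-1}\ge3^d$.

{\bf Flag conjecture.} A cs $d$-polytope has at least $2^dd!$ complete flags.

Sanyal, Werner and Ziegler \cite{SWZ} proved Conjecture A for $d\le4$. It also
holds for unconditional polytopes \cite{CP,SW} and for Hansen polytopes of split
graphs \cite{FHSZ}. Winter \cite{Win} recently deduced the flag conjecture from
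the symmetric Mahler conjecture, whose proof was announced by OpenAI \cite{OAI}.

Kalai also proposed a bound for the individual face numbers: his Conjecture B
says that every cs $f$-vector dominates that of a Hanner polytope. This was
refuted in \cite{SWZ} for all $d\ge5$. To our knowledge, the minimum of $f_k$
over cs polytopes of high dimension has not been determined for any fixed
$k\ge2$, even asymptotically. We determine it exactly.

\begin{thm}\label{thm:fixed}
For every $k\ge1$ there are $d_k$ and $c_k>0$ such that every cs polytope $P$
of dimension $d\ge d_k$ satisfies
\[
 f_k(P)\ \ge\ 2^{k+1}\tbinom d{k+1}+c_k\,d^k\,(f_0(P)-2d).
\]
Thus, up to linear isomorphism, the crosspolytope is the only minimizer of
$f_k$, and the cube is the only minimizer of $f_{d-1-k}$.
\end{thm}

When $k$ grows with $d$ we obtain the following two bounds.

\begin{thm}\label{thm:growing}
Let $1\le j\le d$ and suppose that
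$\varepsilon:=2\sqrt{(j/d)\ln(22d/j)}<1$. Then every cs $d$-polytope satisfies
\[
 f_{j-1}(P)\ \ge\ (1-\varepsilon)^j\,2^j\tbinom dj .
\]
Hence the minimum of $f_{j-1}$ is $(2-o(1))^j\binom dj$ for $j=o(d)$, and it is
$(1-o(1))\,2^j\binom dj$ for $j^3\ln d=o(d)$.
\end{thm}

\begin{thm}\label{thm:all}
There is an absolute constant $c>1$ such that every cs polytope of dimension
$d\ge2$ satisfies
\[
 f_k(P)\ \ge\ c^{\min\{k+1,\,d-k\}}\tbinom{d+1}{k+1}
 \qquad\text{for all }0\le k\le d-1 .
\]
\end{thm}

The crosspolytope and the cube show that the last bound is best possible apart
from the value of $c$.

All three theorems rest on one exact inequality. The \emph{rank} of a face is
its dimension plus one. An \emph{$r$-flag} is a chain of proper faces
$G_1\subset\dots\subset G_r$ in which $G_i$ has rank $i$. Let
$\Phi_r=f_{\{0,\dots,r-1\}}$ be the number of $r$-flags, with $\Phi_0=1$.

\begin{thm}\label{thm:flag}
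Every cs $d$-polytope satisfies
\[
 \sum_{r=0}^d\frac{\Phi_r(P)}{r!}\,t^r\ \ge\ (1+2t)^d\qquad\text{for all }t\ge0 ,
\]
with equality for the crosspolytope.
\end{thm}

For $t\to\infty$ this is the flag conjecture. For $t=1$ it is Conjecture A with
weights: each proper face counts with its number of complete flags divided by
that of a simplex of the same dimension. We have not been able to remove the
weights at $t=1$, and Conjecture A itself remains open.

Section~\ref{sec:flag} proves Theorem~\ref{thm:flag}. It takes its analytic idea
from \cite{OAI}, but it does not assume Mahler's inequality or any other result
of that paper. In Section~\ref{sec:fixed} we prove Theorem~\ref{thm:fixed},
treating polytopes with few and with many vertices separately.
Section~\ref{sec:growing} compares flags with faces by an entropy argument and
gives Theorems~\ref{thm:growing} and~\ref{thm:all}. Two examples in
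Section~\ref{sec:examples} mark the limits of these results.

\section{The flag inequality}\label{sec:flag}

We regard the vertices of $P$ as linear forms on $\CC^d$ and require all of them
to take values in a planar domain $D$. The boundary of $D$ will consist, in the
limit, of two vertical sides and two arcs. Consider the points at which $d$
independent forms lie on $\partial D$. In a natural measure these points have
total mass at least~$1$. The forms on the vertical sides will determine a flag
of $P$, and we shall bound the mass that belongs to each flag.

\subsection{Random bases}

Let $\DD$ be the open unit disc, and let $F:\overline\DD\to\overline D$ be a
homeomorphism that maps $\DD$ conformally onto $D\subset\CC$. Let $A$ be a
complex affine space of dimension $k\ge1$, and let $\ell_1,\dots,\ell_m$ be
non-constant affine functions on $A$ whose linear parts have rank $k$. A
\emph{basis} is a set $I$ of $k$ indices with independent linear parts. For
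uniformly random angles $\theta=(\theta_i)_{i\in I}$ define $z_I(\theta)\in A$
by $\ell_i(z_I(\theta))=F(e^{\mathrm i\theta_i})$, $i\in I$, and put
\[
 p_I=\Pr\bigl[\ell_i(z_I(\theta))\in\overline D\text{ for all }i\notin I\bigr],
 \qquad
 p_I^\circ=\Pr\bigl[\ell_i(z_I(\theta))\in D\text{ for all }i\notin I\bigr].
\]
Part (a) of the next lemma, and its proof by means of high powers, are adapted
from \cite{OAI}.

\begin{lem}\label{lem:bases}
{\rm(a)} If all $\ell_i$ take the value $F(0)$ at a common point, then
$\sum_Ip_I\ge1$.

{\rm(b)} If $F$ is the identity, then $\sum_Ip_I^\circ\le1$.
\end{lem}

\begin{proof}
We use Lelong's theorem \cite[\S15]{Chi}. Let $Z$ be an effective analytic cycle
of pure dimension $k$ in the unit ball of $\CC^m$. Then the volume of $Z$,
divided by the volume of the unit ball of $\CC^k$, is at least the multiplicity
of $Z$ at $0$. If $Z$ is the restriction of an algebraic cycle, this ratio is at
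most the degree of that cycle.

Put $g=F^{-1}$ and $\Omega=\{z\in A:\ell_i(z)\in D\text{ for all }i\}$. For a
positive integer $M$, the map $h=(g(\ell_i)^M)_i:\Omega\to\DD^m$ is holomorphic,
proper and finite. Let $M^k\mu_M$ be the above ratio for the cycle
$h_*[\Omega]$. In case (a), any $k$ linear combinations of the $h_i$ vanish to
order at least $M$ at the common point. So the multiplicity at $0$ is at least
$M^k$, and $\mu_M\ge1$. In case (b), $h$ is a polynomial map of degree $M$, and
B\'ezout's theorem gives $\mu_M\le1$.

By the Cauchy--Binet formula, the volume of the cycle in the unit ball is
$\sum_I\int_{|h|<1}|\det Dh_I|^2$. Substitute $w=h_I(z)$ in the term for $I$.
Almost every $w$ has $M^k$ systems of $M$-th roots, so
\[
 \mu_M=\sum_I\Pr\bigl[z\in\Omega\text{ and }|h(z)|<1\bigr].
\]
Here $w$ is uniform in the unit ball of $\CC^I$, the angles $\theta$ are uniform
and independent of $w$, and $z$ is defined by
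$g(\ell_i(z))=|w_i|^{1/M}e^{\mathrm i\theta_i}$ for $i\in I$.

As $M\to\infty$ we have $z\to z_I(\theta)$ almost surely. If some
$\ell_i(z_I(\theta))$ lies outside $\overline D$, the event fails for large $M$.
If $\ell_i(z_I(\theta))\in D$ for all $i\notin I$, then $|h(z)|\to|w|<1$ and the
event holds for large $M$. By Fatou's lemma,
$\sum p_I^\circ\le\liminf\mu_M\le\limsup\mu_M\le\sum p_I$.
\end{proof}

Let $G\ne P$ be a face of rank $j$ of the cs polytope $P$, possibly empty. The
dual face $G^\diamond=\{x\in P^\dual:v\cdot x=1\text{ for }v\in G\}$ has
dimension $k=d-j$ and is parallel to $L=G^\perp$. Let $V_G$ be the set of
vertices of $P$ outside $\lin G$, and write $\bar v$ for the orthogonal
projection of $v$ to $L$. For $x$ in the relative interior of $G^\diamond$ set
\[
 B_G(x)=\conv\{\rho(v\cdot x)\,\bar v:v\in V_G\},\qquad
 \rho(s)=\frac1{2\pi\sqrt{1-s^2}} .
\]
The following is a case of Baran's inequality for the complex equilibrium
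measure \cite{Bar}, which builds on work of Bedford and Taylor \cite{BT}. We
derive it from the lemma.

\begin{cor}\label{cor:cap}
If $k\ge1$, then $k!\int_{G^\diamond}\vol_kB_G(x)\,dx\le1$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:bases}(b) to $A=\aff G^\diamond+\mathrm iL$ and the
functions $z\mapsto v\cdot z$, $v\in V_G$. Of functions that agree on $A$ up to
sign we keep only one. A function $c+\sum a_le^{\mathrm i\theta_l}$ with real
coefficients has modulus $1$ on a set of positive measure only if it is $\pm1$
or $\pm e^{\mathrm i\theta_l}$. Hence $p_I=p_I^\circ$ for all $I$.

A point $x+\mathrm iy\in A$ satisfies $|\ell_i|\le1$ for all $i$ exactly when
$x\in G^\diamond$ and $v\cdot y\le\sqrt{1-(v\cdot x)^2}$ for all $v\in V_G$. For
$x$ in the relative interior, this says that $y$ lies in the polar of
$2\pi B_G(x)$. Substitute $\cos\theta_i=\ell_i(x)$, and record the sign of
$\sin\theta_i$ by the choice between $v$ and $-v$. This gives
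\[
 1\ \ge\ \sum_Ip_I\ =\
 \int_{G^\diamond}\sum_U\bigl|\det(\rho(u\cdot x)\bar u)_{u\in U}\bigr|\,dx .
\]
The inner sum runs over the signed bases $U$ whose points
$\rho(u\cdot x)\bar u$ lie on a common facet of $B_G(x)$. The simplices spanned
by these points and the origin cover $B_G(x)$.
\end{proof}

\subsection{A domain with two vertical sides}

We prescribe the real part of $F$ on the circle, as in Gross's conformal
Skorokhod embedding \cite{Gro}. Fix $0<\beta<\pi/2$ and put
$\kappa=\pi/(\pi-2\beta)$. For $\nu\ge1$ let
$\delta_\nu(\theta)=(|\theta|/\pi)^\nu$. Define
\[
 X(\theta)=\begin{cases}1,\\ \cos\kappa(\theta-\beta),\end{cases}
 \qquad
 X_\nu(\theta)=\begin{cases}1-\delta_\nu(\theta)&\text{ for }0\le\theta\le\beta,\\
 (1-\delta_\nu(\beta))X(\theta)&\text{ for }\beta\le\theta\le\pi/2.\end{cases}
\]
Extend both to even functions that change sign under
$\theta\mapsto\theta+\pi$. They are Lipschitz, so they are the real parts of the
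boundary values of odd holomorphic functions $F$ and $F_\nu$ that are continuous
on $\overline\DD$. Write $F(e^{\mathrm i\theta})=X(\theta)+\mathrm iY(\theta)$.
Then
\begin{equation}\label{eq:conj}
 Y(\theta)=\frac1\pi\int_0^\pi
 \frac{X(\psi)-X(\theta)}{\cos\psi-\cos\theta}\,\sin\theta\,d\psi ,
\end{equation}
and the same formula gives $Y_\nu$ in terms of $X_\nu$. The Lipschitz constant
of $X_\nu-X$ tends to $0$, so $F_\nu\to F$ uniformly.

On $(0,\pi)$ the function $X_\nu$ is strictly decreasing, and $Y_\nu>0$ by
\eqref{eq:conj}. Hence $F_\nu$ is injective on the circle. It therefore maps
$\DD$ conformally onto the Jordan domain $D_\nu$ with
\[
 \overline{D_\nu}=\{X_\nu(\theta)+\mathrm iy:\ 0\le\theta\le\pi,\
 |y|\le Y_\nu(\theta)\}.
\]
We need two properties of the limit.
\begin{itemize}
\item[(i)] On $(-\beta,\beta)$ the function $Y$ is odd and analytic, with
$Y'>0$. Indeed, in this range
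$Y(\theta)=\frac1\pi\int_\beta^\pi(1-X(\psi))
\frac{\sin\theta}{\cos\theta-\cos\psi}\,d\psi$, and the fraction has derivative
$(1-\cos\theta\cos\psi)/(\cos\theta-\cos\psi)^2>0$.
\item[(ii)] On $(\beta,\pi-\beta)$ the curve $F(e^{\mathrm i\theta})$ is regular
and analytic, and it is not straight. Otherwise $Y$ would be constant there,
since $Y(\pi-\theta)=Y(\theta)$. Then
$F(e^{\mathrm i\theta})-\cos\kappa(\theta-\beta)$ would be constant on the upper
half-plane, whereas $F$ is bounded.
\end{itemize}
The arc in (ii) is the graph of a positive function $\lambda$ on $(-1,1)$.

\subsection{From bases to flags}

\begin{proof}[Proof of Theorem \ref{thm:flag}]
Apply Lemma~\ref{lem:bases}(a) to $F_\nu$, with $A=\CC^d$ and one vertex from
each antipodal pair. Since $F_\nu$ is odd, a vertex $v$ with angle $\theta$ may
be replaced by $-v$ with angle $\theta+\pi$. So we may describe a pair
$(I,\theta)$ as a \emph{configuration}: a set of $d$ linearly independent
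vertices of $P$, each with an angle in $(-\beta,\pi-\beta)$. Configurations
carry the measure $d\theta/(2\pi)^d$.

A configuration determines points $z_\nu=x_\nu+\mathrm iy_\nu$, which converge
to a point $z=x+\mathrm iy$. Call it \emph{good} if, for infinitely many $\nu$,
we have $v\cdot z_\nu\in\overline{D_\nu}$ for all vertices $v$. All limits below
are taken along these $\nu$. By Lemma~\ref{lem:bases}(a) and Fatou's lemma, the
good configurations have measure at least $1$.

Outside a null set, a configuration consists of vertices $v_1,\dots,v_j$ with
angles
\[
 0<|\varphi_1|<\dots<|\varphi_j|<\beta
\]
and a set $U$ of $k=d-j$ vertices with angles in $(\beta,\pi-\beta)$. After
discarding further null sets we may assume the following.
\begin{itemize}
\item[(N1)] No vertex $v\ne v_r$ in $\lin(v_1,\dots,v_r)$ satisfies
$v\cdot y=Y(\varphi_r)$.
\item[(N2)] If a vertex $v$ lies neither in $\lin(v_1,\dots,v_j)$ nor in
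$\pm U$, then $|v\cdot x|\ne1$, and $v\cdot z$ is not on the graph of
$\pm\lambda$.
\end{itemize}
A violation of (N1) is a non-trivial linear relation among the $Y(\varphi_i)$,
which has measure zero by~(i). In (N2), the expansion of $v$ in the basis
involves an element of $U$ and at least one other element. By (i) and (ii), the
derivatives of $v\cdot z$ with respect to the two corresponding angles are
independent over $\R$ almost everywhere. So $v\cdot z$ almost surely avoids any
given set of area zero.

\emph{Step 1: For a good configuration, the sets
$G_r=P\cap\aff(v_1,\dots,v_r)$ form a $j$-flag, and}
\begin{equation}\label{eq:pull}
 |v\cdot y|\le|Y(\varphi_r)|\qquad\text{for all vertices }v\text{ of }G_r .
\end{equation}
The points $x_\nu$ and $x$ lie in $P^\dual$. The face $\{v\in P:v\cdot x=1\}$
contains $v_1,\dots,v_j$, and by (N2) it lies in their span. So it equals $G_j$,
and $x$ is in the relative interior of $G_j^\diamond$. Here $G_0=\varnothing$.

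Suppose that $G_r$ is a face. The affine functions
$v\mapsto(1-v\cdot x_\nu)/\delta_\nu(\varphi_r)$ are non-negative on $P$. On
$\aff G_r$ they converge to the function with value $1$ at $v_r$ and value $0$
at $v_1,\dots,v_{r-1}$. Hence $G_{r-1}$ is a facet of $G_r$.

A vertex $v$ of $G_r$ satisfies $1-v\cdot x_\nu=O(\delta_\nu(\varphi_r))$. For
$|\varphi_r|<\psi<\beta$ we therefore have $v\cdot x_\nu\ge X_\nu(\psi)$ when
$\nu$ is large, and so $|v\cdot y_\nu|\le\max_{[0,\psi]}Y_\nu$. Letting
$\nu\to\infty$ and then $\psi\to|\varphi_r|$ gives \eqref{eq:pull}.

\emph{Step 2: The flag and the angles $\varphi_1,\dots,\varphi_j$ determine
$v_1,\dots,v_j$.} This parallels an argument of Winter \cite{Win} for pulling
triangulations. Take a second good configuration with the same flag and the same
$\varphi_i$, and denote its data by $v'_i$ and $y'$. Let $r$ be the first index
with $v_r\ne v_r'$. The form $y-y'$ vanishes on the facet $G_{r-1}$ of $G_r$, so
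it has the same sign at $v_r$ and at $v_r'$. If $\varphi_r>0$, then
\eqref{eq:pull} gives
\[
 v_r\cdot y=Y(\varphi_r)\ge v_r\cdot y'\qquad\text{and}\qquad
 v_r'\cdot y\le Y(\varphi_r)=v_r'\cdot y' .
\]
If $\varphi_r<0$, both inequalities are reversed. In either case the common sign
is zero. Thus $v_r'\cdot y=Y(\varphi_r)$, contrary to (N1).

\emph{Step 3: For fixed $v_1,\dots,v_j$ and $\varphi_1,\dots,\varphi_j$, the
good choices of $U$ and its angles have measure at most $\kappa^{-k}$.} This is
trivial for $k=0$. Otherwise put $G=G_j$. Given $U$, the angles correspond
injectively to points $x\in G^\diamond$, and
\[
 \frac{d\theta_U}{(2\pi)^k}
 =\kappa^{-k}\bigl|\det(\rho(u\cdot x)\bar u)_{u\in U}\bigr|\,dx .
\]
Now fix $x$. For each good $U$, the point $y$ lies in the polytope
\[
 \{y:\ v_r\cdot y=Y(\varphi_r)\text{ for }r\le j,\quad
 v\cdot y\le\lambda(v\cdot x)\text{ for }v\in V_G\},
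\]
which does not depend on $U$. By (N2), the inequalities that are tight at $y$
are exactly those indexed by $U$. So different sets $U$ give different vertices
of this polytope, whose normal cones in $L$ are generated by the $\bar u$,
$u\in U$. It follows that the simplices
$\conv(\{0\}\cup\{\rho(u\cdot x)\bar u:u\in U\})$ have disjoint interiors. They
lie in $B_G(x)$, so the determinants add up to at most $k!\vol_kB_G(x)$.
Corollary~\ref{cor:cap} completes this step.

The ordered angles $\varphi_1,\dots,\varphi_j$ range over a set of measure
$(\beta/\pi)^j/j!$. The three steps together yield
\[
 1\ \le\ \sum_{j=0}^d\Phi_j\,\frac{(\beta/\pi)^j}{j!}\,\kappa^{-(d-j)} .
\]
Put $t=\kappa\beta/\pi=\beta/(\pi-2\beta)$. Then $\kappa=1+2t$, and $t$ takes
every positive value as $\beta$ varies.
\end{proof}

\section{Faces of fixed dimension}\label{sec:fixed}

In this section $k\ge1$ is fixed and $j=k+1$. The cs $d$-polytope $P$ has $2n$
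vertices, and $a=n-d$. If $a=0$, then $P$ is a crosspolytope, so we assume
$a\ge1$. We consider sequences of polytopes with $d\to\infty$. Such a sequence
is \emph{small} if $a=o(d)$, and \emph{large} if $a/d$ has a positive finite
limit.

A \emph{code} of an $r$-flag is a sequence of vertices
$v_i\in G_i\setminus G_{i-1}$, $1\le i\le r$. Any code determines the flag. The
flag is \emph{simplicial} if $G_r$ is a simplex. The number $S_r$ of simplicial
$r$-flags counts the simplex faces of rank $r$ with an ordering of their
vertices, so $S_r\le r!\,f_{r-1}$. A face of rank $r$ is covered by at least
$d+1-r$ faces. Hence
\begin{equation}\label{eq:start}
 \text{at least }d(d-1)\cdots(d-k+1)\text{ of the $j$-flags start at any given vertex.}
\end{equation}

\subsection{Non-simplicial flags}

\begin{lem}\label{lem:rare}
Let $r$ be fixed.

{\rm(a)} We have $\Phi_r-S_r=o(n^r)$.

{\rm(b)} There is a set $W$ of at most $2(r+1)a$ vertices such that every
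non-simplicial $r$-flag has a code with at least two entries in $W$.
\end{lem}

\begin{proof}
In a non-simplicial flag let $G=G_i$ be the first face that is not a simplex.
Then $\sigma=G_{i-1}$ is a simplex and a facet of $G$.

(a) It suffices to show that there are $o(n^i)$ such pairs $(\sigma,G)$. A
minimal non-simplex face of $G$, say of rank $h$, is a simplicial polytope other
than a simplex. So some $h-1$ of its vertices lie in none of its proper faces.
Consequently $G$ is the smallest face containing some $i-1$ vertices, and there
are at most $(2n)^{i-1}$ faces $G$.

The faces $G$ with at most $m$ vertices give at most $m^i(2n)^{i-1}$ pairs. If
$G$ has more than $m$ vertices, then the pair is determined by $\sigma$ together
with any one of more than $m-i$ vertices. These faces give at most
$(2n)^i/(m-i)$ pairs. Now let $m$ tend to infinity slowly.

(b) Choose one vertex from each antipodal pair. The linear dependencies among
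these $n$ vectors form a space of dimension $a$. Select circuits of size at most
$r+1$ one after another, each containing an element not used before. Their
dependencies are linearly independent, so the process stops after at most $a$
steps. Let $W$ consist of the elements used and their antipodes.

The face $G$ has two vertices $v,v'$ outside $\sigma$. The set
$\sigma\cup\{v,v'\}$ is dependent and contains no antipodal pair. Its circuit
contains $v$, $v'$ and an element of $\sigma$, and all of these lie in $W$.
Choose a code with $v_i=v$.
\end{proof}

\subsection{Small polytopes}

For small polytopes we recover \eqref{eq:stanley}, with the correct asymptotics
for its second term.

\begin{prop}\label{prop:small}
Along a small sequence,
$f_k\ge2^{k+1}\binom d{k+1}+(1-o(1))\binom dk(f_0-2d)$.
\end{prop}

\begin{proof}
Call a set of vertices \emph{admissible} if it contains no antipodal pair. Call
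an admissible set \emph{bad} if it is not the vertex set of a simplex face. Let
$b_r$ be the proportion of bad sets among the admissible $r$-sets. There are
$T_r=2^rn(n-1)\cdots(n-r+1)$ ordered admissible $r$-sets. Codes are admissible,
so $\Phi_r\le T_r$ for all $r$. For fixed $r$, Lemma~\ref{lem:rare}(b) gives
\[
 T_r-\Phi_r=T_r\bigl(b_r-O(a^2/n^2)\bigr).
\]
Theorem~\ref{thm:flag} with $t=\tau/(2n)$ yields
\[
 \sum_{r=0}^n(T_r-\Phi_r)\frac{t^r}{r!}\ \le\ (1+2t)^n-(1+2t)^d\ \le\
 \frac an\,\tau e^\tau .
\]
All terms on the left are non-negative, so $b_r=O(a/n)$ for each $r$. Every
subsequence thus has a further subsequence along which all the limits
$\sigma_r=\lim nb_r/a$ exist. They satisfy
$\sum_r\sigma_r\tau^r/r!\le\tau e^\tau$ for all $\tau>0$, and therefore
\begin{equation}\label{eq:sigma}
 \liminf_{r\to\infty}\sigma_r/r\le1 .
\end{equation}
We claim that $\sigma_j\le j(1-2^{-k})$.

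Let $q(v)$ be the proportion of bad sets among the admissible $j$-sets that
contain the vertex $v$. By Lemma~\ref{lem:rare}(b), only $O(an^{k-1})$ of the
flags in \eqref{eq:start} are non-simplicial. Hence $q(v)\le1-2^{-k}+o(1)$,
uniformly in $v$. Fix $\eta>0$. The average of $q$ is $b_j$, so only $O(a)$
vertices have $q(v)>\eta$. Let $\mathcal B$ be the family of bad $j$-sets that
contain at most one such vertex. Its proportion is $b_j-O(a^2/n^2)$, and
\[
 \sum_{v\in e}q(v)\le1-2^{-k}+j\eta+o(1)\qquad\text{for all }e\in\mathcal B .
\]
Fix $r\ge2j$, and let $Z$ count the members of $\mathcal B$ inside a uniformly
random admissible $r$-set $R$. Given $e\in\mathcal B$ with $e\subseteq R$, sort
the $j$-subsets of $R$ by whether they meet $e$ in one vertex, in at least two,
or in none. This shows
\[
 \EE[Z\mid e\subseteq R]\ \le\ \tbinom rk(1-2^{-k}+j\eta)+Cr^{k-1}+o(1),
\]
where $C$ depends only on $k$. If $Z>0$, then $R$ is bad. Thus
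\[
 b_r\ \ge\ \frac{(\EE Z)^2}{\EE Z^2}\ \ge\
 \frac{\EE Z}{\max_e\EE[Z\mid e\subseteq R]}
\]
whenever $\mathcal B$ is non-empty. In the limit,
\[
 \sigma_r\ \ge\ \frac{\binom rj\,\sigma_j}{\binom rk(1-2^{-k}+j\eta)+Cr^{k-1}} .
\]
Divide by $r$, use \eqref{eq:sigma}, and let $\eta\to0$. This proves the claim.

Finally, $T_j=2^jj!\binom dj+(1+o(1))\,2^jj\,ad^k$, while the claim gives
$T_jb_j\le(1-2^{-k}+o(1))\,2^jj\,ad^k$. Hence
$j!f_k\ge T_j(1-b_j)\ge2^jj!\binom dj+(2j-o(1))\,ad^k$, as required.
\end{proof}

\subsection{Large polytopes}

In any simplicial complex, the numbers of ordered faces satisfy
$S_r\le S_j^{r/j}$ for $r\ge j\ge1$. This follows from Shearer's inequality
\cite{CGFS}, applied to the projections onto the $r$ cyclic intervals of $j$
coordinates.

\begin{prop}\label{prop:large}
Along a large sequence, $\liminf j!f_k/(2d)^j>1$.
\end{prop}

\begin{proof}
Let $a/d\to\alpha>0$. Suppose that $S_j\le j!f_k\le(2^j+o(1))d^j$ along a
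subsequence. Choose $1<\xi<2$ with $2^j/\xi^k<2+\alpha$ and $\xi^j>2^j-\alpha$.
Call a vertex \emph{light} if at most $(\xi d)^k$ simplicial $j$-flags start at
it, and \emph{heavy} otherwise.

For large $d$ there are at most $(2+\alpha)d$ heavy vertices, hence at least
$(\alpha-o(1))d$ light ones. By \eqref{eq:start} and Lemma~\ref{lem:rare}(a), at
least $(\alpha-o(1))d^j$ simplicial $j$-flags start at light vertices. So at
most $(\xi d)^j$ simplicial $j$-flags involve only heavy vertices.

Consider the complex of simplex faces of $P$. Apply Shearer's inequality to its
restriction to the heavy vertices, and to the link of each light vertex. For
$r\ge j$ this gives
\[
 S_r\ \le\ (\xi d)^r+2nr\,(\xi d)^{r-1}.
\]
By Lemma~\ref{lem:rare}(a) there is a constant $C$ with
$\limsup\Phi_r/d^r\le C(r+1)\xi^r$ for all $r$. Put $t=\tau/d$ in
Theorem~\ref{thm:flag}. Since $\Phi_r\le(2n)^r$, we may pass to the limit term
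by term. We get $e^{2\tau}\le C(1+\xi\tau)e^{\xi\tau}$, which is false for large
$\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
If the theorem fails, there is a sequence with $d\to\infty$, $a\ge1$ and
$f_k\le2^j\binom dj+o(ad^k)$. By a theorem of Hinman \cite{Hin}, every
$d$-polytope satisfies $f_k\ge\binom{\lfloor d/2\rfloor}{k}f_0$. Hence $a=O(d)$,
and some subsequence is small or large. This contradicts
Proposition~\ref{prop:small} or Proposition~\ref{prop:large}. The statement
about the cube follows by polarity.
\end{proof}

\section{Faces of growing dimension}\label{sec:growing}

\subsection{Flags versus faces}

When the rank grows with $d$, Lemma~\ref{lem:rare} no longer applies. We replace
it by an inequality that needs no symmetry.

\begin{prop}\label{prop:entropy}
Let $P$ be any $d$-polytope, let $j\ge1$, and put $x=(j!f_{j-1})^{1/j}$. Then
\[
 \Phi_r\ \le\ f_{j-1}^{\,2}\,x^r\qquad\text{for }2j\le r\le d .
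\]
\end{prop}

\begin{proof}
Let $\varnothing=G_0\subset G_1\subset\dots\subset G_r$ be a uniformly random
$r$-flag. This is a Markov chain. With $\Ent$ denoting entropy, put
$u_i=\Ent(G_i\mid G_{i-1})$ and $w_i=\Ent(G_{i-1}\mid G_i)$. Then
$\sum u_i=\ln\Phi_r$ and $\sum w_i\le\ln\Phi_r$.

For $0<i<r$, the \emph{flip} at $i$ replaces $G_i$ by the other face $G_i'$
between $G_{i-1}$ and $G_{i+1}$. Flips preserve the uniform distribution. Since
$G_{i+1}=G_i\vee G_i'$, we have
\[
 u_{i+1}=\Ent(G_{i+1}\mid G_i,G_{i-1})\le\Ent(G_i'\mid G_{i-1})=u_i .
\]
Dually, $w_i\le w_{i+1}$. The main step is the inequality
\begin{equation}\label{eq:key}
 \Ent(G_i\mid G_{i-1},G_j)\ \le\ \ln(j-i+1)+u_i-u_j\qquad\text{for }1\le i\le j.
\end{equation}

Put $m=j-i+1$ and condition on $R=G_{i-1}$ and $T=G_j$. The interval $[R,T]$ is
the face lattice of a pointed cone of dimension $m$. Take a uniformly random
maximal chain $R=E_0\subset\dots\subset E_m=T$. Let $A_l$ be the atom of the
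chain obtained by flipping at $l-1,l-2,\dots,1$ in this order. Each $A_l$ has
the conditional distribution of $G_i$. Since $E_{l-1}\cap E'_{l-1}=E_{l-2}$,
induction shows that $A_l$ lies in $E_l$ but not in $E_{l-1}$. So the rays
$A_1,\dots,A_m$ are linearly independent.

The dual construction, applied to a second, independent chain, gives facets
$C_1,\dots,C_m$ of the cone. Each has the conditional distribution of $G_{j-1}$,
and their normals are linearly independent. The matrix that pairs the rays with
the normals is invertible. Hence there is a permutation $\pi$ with
$A_l\not\subseteq C_{\pi(l)}$ for all $l$.

Choose $l$ uniformly and set $(A,C)=(A_l,C_{\pi(l)})$. Then $A$ and $C$ have the
conditional distributions of $G_i$ and $G_{j-1}$, and $A\vee C=T$. For any atom
$A^*$ and facet $C^*$,
\[
 \Pr[A=A^*,C=C^*]\le\frac1m\sum_{l,l'}\Pr[A_l=A^*]\Pr[C_{l'}=C^*]
 =m\Pr[A=A^*]\Pr[C=C^*].
\]
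So the mutual information of $A$ and $C$, given $R$ and $T$, is at most $\ln m$.
Therefore
\[
 \Ent(A\mid R)+\Ent(C\mid R)\ \ge\ \Ent(A,C\mid R)\ \ge\
 \Ent(T\mid R)+\Ent(A\mid R,T)+\Ent(C\mid R,T)-\ln m .
\]
Here $\Ent(A\mid R)=u_i$ and
$\Ent(T\mid R)+\Ent(C\mid R,T)-\Ent(C\mid R)=\Ent(T\mid C,R)=u_j$. This proves
\eqref{eq:key}.

Summing \eqref{eq:key} over $i$ gives
\[
 \ln f_{j-1}\ \ge\ \Ent(G_j)=\sum_{i\le j}\bigl(u_i-\Ent(G_i\mid G_{i-1},G_j)\bigr)
 \ \ge\ ju_j-\ln j! .
\]
Thus $u_i\le\ln x$ for all $i\ge j$. Since the $w_i$ increase, we also have
\[
 \sum_{i\le j}u_i=\Ent(G_j)+\sum_{i\le j}w_i\ \le\ \ln f_{j-1}+\frac jr\ln\Phi_r .
\]
Altogether $(1-j/r)\ln\Phi_r\le\ln f_{j-1}+(r-j)\ln x$. The proposition follows,
because $1-j/r\ge\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growing}]
We may assume $f_{j-1}\le2^j\binom dj$, so that $x\le2d$. The hypothesis
$\varepsilon<1$ implies $j\le d/4$. For $r<2j$, each $r$-flag has at least $d/2$
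extensions by one step, so $\Phi_r\le(2/d)^{2j-r}\Phi_{2j}$. With
Proposition~\ref{prop:entropy} we get $\Phi_r\le Qx^r$ for all $r$, where
\[
 Q=16^jf_{j-1}^{\,2},\qquad \ln Q\le2j\ln(8ed/j)\le2j\ln(22d/j).
\]
Theorem~\ref{thm:flag} now gives $2dt-2dt^2\le d\ln(1+2t)\le\ln Q+xt$. For
$t=\sqrt{(\ln Q)/(2d)}$ this becomes
$x\ge2d-2\sqrt{2d\ln Q}\ge2d(1-\varepsilon)$. Hence
$f_{j-1}=x^j/j!\ge(1-\varepsilon)^j2^j\binom dj$.
\end{proof}

\subsection{The middle dimensions}

An excess of faces of low rank can be moved to higher ranks, by writing each
face as an intersection of larger ones.

\begin{lem}\label{lem:meet}
Let $P$ be any $d$-polytope, $m=d+1$, $1\le j\le d$ and $q\ge1$. Let $N$ be the
size of the intersection of $q$ independent, uniformly random $j$-subsets of an
$m$-set. Then, with $f_{-1}=1$,
\[
 \Bigl(f_{j-1}\big/\tbinom mj\Bigr)^q\ \ge\ \EE\Bigl[f_{N-1}\big/\tbinom mN\Bigr].
\]
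\end{lem}

\begin{proof}
Let $R$ be a face of rank $r\le j$. View $[R,P]$ as the face lattice of a
pointed cone, and fix a maximal chain $E_0\subset\dots\subset E_{m-r}$ in it.
The \emph{level} of a non-zero vector is the least $i$ such that it lies in
$\lin E_i$.

We choose faces $E(S)$ for $S\subseteq\{1,\dots,m-r\}$, starting with
$E(\varnothing)=E_0$. For $s=\max S$, let $E(S)$ cover $E(S\setminus\{s\})$ and
lie in $E_s$ but not in $E_{s-1}$. The levels that occur in $\lin E(S)$ are then
exactly the elements of $S$. So the faces $E(S)$ are distinct, and sets with
empty intersection give faces with intersection $R$.

Let $M_r$ be the number of $q$-tuples of $(j-r)$-subsets of an $(m-r)$-set that
have empty intersection. Sorting $q$-tuples of faces by their intersection, we
obtain $f_{j-1}^{\,q}\ge\sum_rf_{r-1}M_r$. Finally,
$\Pr[N=r]=\binom mrM_r/\binom mj^q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
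By polarity we may assume $j=k+1\le m/2$, where $m=d+1$. Since
$\binom dr=(1-r/m)\binom mr$, Theorem~\ref{thm:growing} provides an absolute
$\delta>0$ with
\[
 f_{r-1}\ge(3/2)^r\tbinom mr\qquad\text{for }r\le\delta m .
\]
It remains to treat $\delta m<j\le m/2$. Fix $q$ with $2^{-q}\le\delta/2$. The
variable $N$ of Lemma~\ref{lem:meet} has mean
$\mu=m(j/m)^q\in[\delta^qm,\delta m/2]$. It is a sum of negatively correlated
indicators, so its variance is at most $\mu$. For large $m$ it lies in
$[\mu/2,2\mu]$ with probability at least $\frac12$. Hence
\[
 \Bigl(f_{j-1}\big/\tbinom mj\Bigr)^q\ \ge\ \tfrac12\,(3/2)^{\delta^qm/2},
\]
which proves the theorem for large $d$.

For the finitely many remaining $d\ge2$ it is enough to know that
$f_k>\binom{d+1}{k+1}$. A facet $G$ contains at least $\binom d{k+1}$ faces of
dimension $k$. A vertex $v$ of $-G$ lies in at least $\binom dk$ others. A
second vertex of $-G$ lies in a $k$-face that avoids $v$.
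\end{proof}

\section{Two examples}\label{sec:examples}

\begin{example}
The cube satisfies
\[
 \frac{f_k(C_d)}{f_k(C_d^\dual)}=2^{d-2k-1}\,\frac{k+1}{d-k},
\]
which equals $1$ for $d=2k+1$. So Theorem~\ref{thm:fixed} requires $d_k\ge2k+2$.
We do not know whether $d_k=2k+2$ suffices.

Stacking pyramids on antipodal pairs of facets, starting from $C_d^\dual$, gives
equality in \eqref{eq:stanley}. Hence the order $d^k(f_0-2d)$ in
Theorem~\ref{thm:fixed} and the coefficient in Proposition~\ref{prop:small} are
both best possible. That coefficient does not extend to all cs polytopes, since
$f_k(C_d)=2^{-k}\binom dkf_0(C_d)$.
\end{example}

\begin{example}
Removing the weights from Theorem~\ref{thm:flag} leads to the polynomial
$e_P(t)=\sum_{r=0}^df_{r-1}t^r-(1+2t)^d$. The table shows it for the $3$-cube
and for the Hansen polytope $H(G_4)$ of the path on four vertices, a
counterexample to Conjecture B found in \cite{SWZ}.
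\[
\begin{array}{l|l|l}
 P&f(P)&e_P(t)\\ \hline
 C_3&(8,12,6)&2t-2t^3\\
 H(G_4)&(16,64,98,64,16)&6t+24t^2+18t^3-16t^4-16t^5
\end{array}
\]
The cube shows that the weights cannot be dropped for any $t>1$. Both
polynomials are non-negative on $[0,1]$, and it is natural to ask whether this
holds for every cs polytope. The endpoint $t=1$ is Conjecture A.
\end{example}

\begin{small}
\begin{thebibliography}{99}
\bibitem{AC} A. A'Campo-Neuen, On toric $h$-vectors of centrally symmetric
polytopes, \emph{Arch. Math.} 87 (2006), 217--226.
\bibitem{AL} B. Ammann and C. L\"oh, A quadratic lower bound for the number of
minimal geodesics, arXiv:2311.01626.
\bibitem{Bar} M. Baran, Complex equilibrium measure and Bernstein type theorems
for compact sets in $\R^n$, \emph{Proc. Amer. Math. Soc.} 123 (1995), 485--494.
\bibitem{BL} I. B\'ar\'any and L. Lov\'asz, Borsuk's theorem and the number of
facets of centrally symmetric polytopes, \emph{Acta Math. Acad. Sci. Hungar.} 40
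(1982), 323--329.
\bibitem{BT} E. Bedford and B. A. Taylor, The complex equilibrium measure of a
symmetric convex set in $\R^n$, \emph{Trans. Amer. Math. Soc.} 294 (1986),
705--717.
\bibitem{CP} G. R. Chambers and E. Portnoy, A note on Kalai's $3^d$ conjecture,
\emph{Electron. J. Combin.} 33 (2026), P3.24.
\bibitem{Chi} E. M. Chirka, \emph{Complex Analytic Sets}, Kluwer, 1989.
\bibitem{CGFS} F. R. K. Chung, R. L. Graham, P. Frankl and J. B. Shearer, Some
intersection theorems for ordered sets and graphs, \emph{J. Combin. Theory
Ser. A} 43 (1986), 23--37.
\bibitem{FLM} T. Figiel, J. Lindenstrauss and V. D. Milman, The dimension of
almost spherical sections of convex bodies, \emph{Acta Math.} 139 (1977), 53--94.
\bibitem{FHSZ} R. Freij, M. Henze, M. W. Schmitt and G. M. Ziegler, Face numbers
of centrally symmetric polytopes produced from split graphs, arXiv:1201.5790.
\bibitem{Gro} R. Gross, A conformal Skorokhod embedding, \emph{Electron. Commun.
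Probab.} 24 (2019).
\bibitem{Hin} J. Hinman, A positive answer to B\'ar\'any's question on face
numbers of polytopes, \emph{Combinatorica} 43 (2023), 953--962.
\bibitem{Kal} G. Kalai, The number of faces of centrally-symmetric polytopes,
\emph{Graphs Combin.} 5 (1989), 389--391.
\bibitem{Nov} I. Novik, A tale of centrally symmetric polytopes and spheres,
arXiv:1711.09310.
\bibitem{OAI} OpenAI, The symmetric Mahler conjecture and its equality cases,
preprint, 2026, \texttt{github.com/openai/math}.
\bibitem{SWZ} R. Sanyal, A. Werner and G. M. Ziegler, On Kalai's conjectures
concerning centrally symmetric polytopes, \emph{Discrete Comput. Geom.} 41
(2009), 183--198.
\bibitem{SW} R. Sanyal and M. Winter, Kalai's $3^d$ conjecture for unconditional
and locally anti-blocking polytopes, arXiv:2308.02909.
\bibitem{Sta} R. P. Stanley, On the number of faces of centrally-symmetric
simplicial polytopes, \emph{Graphs Combin.} 3 (1987), 55--66.
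\bibitem{Win} M. Winter, A relation between Mahler volume and flag number for
convex polytopes, arXiv:2610.09990.
\end{thebibliography}
\end{small}

\end{document}
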